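# The Eyring–Kramers law for arbitrary analytic potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every nonzero eigenvalue of the Witten Laplacian of a real analytic potential satisfies $\lambda_k(h)\sim h^{\alpha_k}\ell_k(h)e^{-2S_k/h}$, where $\ell_k$ is slowly varying and belongs to a fixed Hardy field. No assumption is made on the critical set. We also show that the classical form of the prefactor fails: for polynomial potentials with a single isolated saddle, $\alpha_k$ can be irrational and $\log|\log h|$ can occur.

## 1. Introduction

Let $0=\lambda_1(h)<\lambda_2(h)\le\cdots$ be the eigenvalues of
$$\Delta_V=-h^2\Delta+|\nabla V|^2-h\Delta V .$$
They are also the eigenvalues of the form $h^2\int|\nabla u|^2e^{-2V/h}$ on $L^2(e^{-2V/h})$. An Eyring–Kramers law gives them up to a factor $1+o(1)$ as $h\to0$.

### Previous results

Such laws, for eigenvalues or for the related capacities and transition times, are known for:

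- Morse potentials (Bovier–Gayrard–Klein [BGK], Helffer–Klein–Nier [HKN], Michel [M]);
- certain nonquadratic normal forms (Berglund–Gentz [BG]);
- Morse–Bott potentials (Assal–Bony–Michel [ABM]);
- non-branching saddles modelled on $G(x')-g(x_1)$ with $g,G$ convex (Avelin–Julin–Viitasaari [AJV]);
- critical points with normal form $\sum t_ix_i^{\nu_i}$, under conditions on the charts, exponents and critical values (Delande [De]);
- two arbitrary analytic wells joined by one Morse saddle (Wang–Zhu [WZ]).

All of these use a model for the saddles. Without one, the known results give the exponential rate with polynomial bounds on the prefactor (Holley–Kusuoka–Stroock [HKS], Miclo [Mi]), or the exponential rate for all differential forms (Le Peutrec–Nier–Viterbo [LNV]). To my knowledge, even the existence of the exponent of $h$ was open for polynomial potentials.

### New results

We work in either of two settings.

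**(a)** $V$ is analytic on a compact connected analytic Riemannian manifold.

**(b)** $V\in C^\infty(\mathbb R^d)$ satisfies $V\ge-C$, $|\nabla V|\ge1/C$ and $|\Delta V|\le C|\nabla V|^2$ outside a compact set. Moreover, $V$ is analytic, or it has finitely many critical points and is analytic near each of them in some smooth chart.

Setting (b) contains the class studied in [De]. By finite determinacy, it contains every smooth potential with this confinement whose critical points have finite Milnor number.

Let $\mathcal C(x,S)$ be the component of $\{V<V(x)+S\}$ containing $x$. Let $S_k$ be the supremum of the $S>0$ for which there are $k$ disjoint sets $\mathcal C(x_i,S)$, with $S_k=0$ if there is no such $S$. These are the usual barrier heights.

*Definable* means definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$. By [DMM], a definable function of $h$ is given near $0^+$ by a finite expression involving field operations, $\exp$, $\log$ and restricted analytic functions. These germs form a Hardy field, so each is eventually monotone.

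**Theorem 1.** *In settings (a) and (b), for every $k\ge2$ there are $\alpha_k\in\mathbb R$ and a positive definable function $\ell_k$, with $h\ell_k'/\ell_k\to0$, such that*
$$\lambda_k(h)=(1+o(1))\,h^{\alpha_k}\,\ell_k(h)\,e^{-2S_k/h}.$$
*In setting (a), if $V$ varies in a definable family, then $\alpha_k$ is a definable function of the parameter.*

In particular, $\lambda_k/\varphi$ has a limit in $[0,\infty]$ for every positive definable $\varphi$. So any estimate $\lambda_k\asymp\varphi$ improves to $\lambda_k\sim c\varphi$. The theorem includes the eigenvalues with $S_k=0$, and hence the spectral gap above the metastable ones.

Laplace integrals with analytic phase have prefactors $ch^\alpha|\log h|^m$ with $\alpha\in\mathbb Q$ and $m\in\mathbb N$. Eigenvalues behave differently.

**Theorem 2.** *(i) For $0<c<1$, the polynomial $V=(y^2-x^3)^2-cx^6+x^8$ on $\mathbb R^2$ has exactly three critical points: the origin and two nondegenerate minima $\mathbf m_\pm$. With $S=27c^4/256$ and $A=3\sqrt\pi\,(h/2)^{1/12}(|\log h|/6)^{7/12}$,*
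$$\lambda_2\sim\frac h\pi\sqrt{\det\operatorname{Hess}V(\mathbf m_+)}\;2^{c/2}\,\frac{\Gamma(1-c)}{\Gamma(c)}\,A^{1-2c}\,e^{-2S/h}.$$
*Thus $\alpha_2=(13-2c)/12$ varies continuously with $c$.*

*(ii) For $(x,y,s,t)\in\mathbb R\times\mathbb R^3\times\mathbb R\times\mathbb R$, let*
$$V=(|y|^2-x^2)^2-x^8+x^{10}+s^2t^2+x^4(s^2+t^2)+(s^2+t^2)^3 .$$
*Then $\lambda_2\sim C\,h\,e^{-2S/h}/\log|\log h|$ for some $C>0$, with $S=4^4/5^5$.*

Theorem 1 gives neither a closed formula for $\alpha_k,\ell_k$ nor a rate of convergence. I do not know whether $\ell_k$ is always asymptotic to a constant times a product of powers of iterated logarithms.

Theorem 1 comes from a general result. For a bounded $C^1$ submanifold $M\subset\mathbb R^N$, call $u$ *admissible* if it is continuous on $\overline M$ and locally $W^{1,1}$ on $M$.

**Theorem 3.** *Let $(M_p,w_p)_{p\in P}$ be a definable family of bounded $C^1$ submanifolds of $\mathbb R^N$ with positive integrable weights. Let $\Lambda_k(p)$ be the $k$-th min–max value of $\int|\nabla u|^2w_p/\int u^2w_p$ on admissible functions, and assume $0<\Lambda_k(p)<\infty$. For every $\varepsilon>0$ there is a definable $F$ with $|\Lambda_k/F-1|\le\varepsilon$ on $P$.*

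The metric must be the induced one. For example, flat tori with
$$\Lambda_2=\min_{(a,b)\in\mathbb Z^2\setminus0}\big((a-\sqrt2\,b)^2+h^2b^2\big)$$
form a definable family of metrics, and $\Lambda_2/h$ oscillates.

The core of the paper is Theorem 4 below, which says that weighted Dirichlet energies have definable almost-minimizers. We prove it by induction on the dimension. If one minimizes on slices and chooses the almost-minimizers definably, o-minimality controls their derivatives across the slices. This takes the place of a normal form.

## 2. Tame tools

We work in a $(2^{\aleph_0})^+$-saturated nonstandard extension ${}^*\mathbb R$. An object is *tame* if it is a member of a definable family at a possibly nonstandard parameter. All other functions are internal.

"Finite" means standard finite. A number is *limited* if it is bounded by a real number. Until the end of the proof of Theorem 3, $\approx$ and $o(1)$ refer to infinitesimals, and $\varepsilon,\eta,\delta,\gamma,C$ are standard positive numbers.

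We use cell decomposition, definable choice and uniform finiteness freely [D1], together with the following facts.

- **(V)** A tame function with values in $[-1,1]$ has variation at most $C$ on every line. In particular, continuous tame functions are admissible.
- **(St)** The standard part of a tame set of dimension $<k$ is closed, definable and of dimension $<k$ [D2].
- **(S)** Suppose that for each $t$ in an internal set there is a tame object with a given internal property. Then these objects can be taken from one tame family. This follows from saturation, since there are only $2^{\aleph_0}$ definable families.

A *manifold* is a tame $C^1$ submanifold $M\subset{}^*\mathbb R^N$ contained in a ball of possibly unlimited radius. We write $\nabla$ for its tangential gradient. A *tame measure* is one with a tame integrable density.

**Lemma 2.1.** *If $g>0$ is tame and continuous on an interval, there is a continuous tame $G$ with $|G'/g-1|\le\varepsilon$ off a finite set. If $g$ depends tamely on parameters, so can $G$.*

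*Proof.* The argument adapts Rosenlicht's asymptotic integration in Hardy fields [R]. Let $K$ be the definable closure of $\mathbb R$ and the parameters of $g$. A $K$-definable property that holds at some $t\notin K$ holds on a $K$-definable interval around $t$.

By saturation, it suffices to find for each $t\notin K$ a $K$-definable $G$ satisfying the inequality at $t$. Finitely many such functions can then be patched by adding constants. The version with parameters follows from (S) and definable choice.

Let $v$ be the valuation whose ring consists of the limited numbers. All functions below are $K$-definable and evaluated at $t$. We first observe:

$(*)$ If $d\log|f_1|/d\log|f_2|$ is limited and $v(f_2)\in v(K^\times)$, then $v(f_1)\in v(K^\times)$.

Indeed, on a $K$-definable interval around $t$, this derivative has a standard bound and $f_2$ is monotone and varies by a bounded factor. So $f_1(t)$ is comparable to the value of $f_1$ at a point of $K$.

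We construct $x_n,g_n$ with $g_nx_n'/g\approx1$, starting from $x_0=t$ and $g_0=g$. If $v(g_n)\in v(K^\times)$, then $g_n/c\approx1$ for some $c\in K$, and we stop with $G=cx_n$. Otherwise put
$$y_n=g_n\big/(dg_n/dx_n),\qquad a_n=dy_n/dx_n .$$

- If $a_n$ is limited and $a_n\not\approx-1$, stop with $G=g_ny_n/(1+\operatorname{st}a_n)$.
- If $a_n$ is unlimited, take a $K$-definable $x_n$-interval on which $|a_n|\ge2/\varepsilon$ and $y_n\ne0$. One of its endpoints $\theta$ satisfies $|x_n-\theta|\le\varepsilon|y_n|/2$. Stop with $G=g_n(x_n-\theta)$.
- If $a_n\approx-1$, continue with $x_{n+1}=\log|y_n|$ and $g_{n+1}=-g_ny_n$.

Suppose the process never stops. Then for all $n$,
$$\frac{d\log|g_n|}{d\log|y_n|}=\frac1{a_n}\approx-1,\qquad \frac{d\log|y_{n+1}|}{d\log|y_n|}=a_{n+1}\Big(1+\frac1{a_n}\Big)\approx0 .$$
Suppose a finite product $\prod_{j\ge n}y_j^{q_j}$, with integer exponents and $q_n\ne0$, had its valuation in $v(K^\times)$. Then $(*)$ would give $v(g_n)\in v(K^\times)$, and the process would have stopped. So the $v(y_n)$ are $\mathbb Q$-independent modulo $v(K^\times)$.

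On the other hand, each $y_n$ is a rational function of derivatives of $g$. By [DMM, §4], $g$ is given near $t$ by a term, with $r$ subterms say. By the chain rule, all its derivatives lie in the $\mathbb R_{\mathrm{an}}$-definable closure of $K$ and the values of these subterms. Adjoining one element to such a closure raises the rational rank of the value group by at most one [DMM, §3]. So at most $r$ of the $v(y_n)$ are independent, a contradiction. ∎

Let $\pi:M\to{}^*\mathbb R^k$ be a coordinate projection, and put $d=\dim M$. Lemma 2.1 has two consequences.

- **(I)** The integrals of a tame family of nonnegative functions agree with a tame function of the parameter up to a factor $1\pm\varepsilon$. The value $\infty$ is allowed.
- **(K)** Let $\pi$ be a submersion and $\mu$ a tame measure. Up to a $\mu$-null set, $M$ is a finite disjoint union of images of tame $C^1$ embeddings $\Gamma_j$. Each is defined on an open subset of full measure in $T_j\times(0,1)^{d-k}$, and
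$$\pi\Gamma_j(t,s)=t,\qquad\Gamma_j^*\mu=q_j\,dt\,ds,\qquad m_j(t)/2\le q_j\le m_j(t),$$
where $m_j>0$ is tame.

For (I), decompose into cells and integrate one variable at a time. For (K), take a cell decomposition with $t$ as the first coordinates. Starting with the last one, replace each fibre coordinate by the normalized approximate primitive of the density. This is an approximate Knothe rearrangement.

*Generic* means outside a closed tame set of dimension $<k$. A generic $t$ is a regular value of $\pi$, and the slice $M_t$ has closure $\overline M\cap\pi^{-1}(t)$. Over the generic set we have $\mu=\int\mu_t\,dt$ with tame measures $\mu_t$. A tame function that is continuous on each $\overline{M_t}$ is continuous over a generic set [D1, Ch. 6]. We write $\nabla'$ for the gradient along slices.

**Lemma 2.2.** *(a) For tame $g\ge0$ on ${}^*\mathbb R^k$, there is a closed tame $Y$ of dimension $<k$ such that $g(t)\le Cr^{-k}\int_{B(t,r)}g$ whenever $B(t,r)\cap Y=\emptyset$.*

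*(b) Let $f:M\to[-1,1]^n$ be tame. There is a tame $g\geq 0$ whose integral is limited on limited boxes (on the whole line if $k=1$), with the following property. At almost every $x$ over a generic $t$, there are $v_1,\dots,v_k\in T_xM$ with $d\pi(v_i)=e_i$ and $|df(v_i)|\le g(t)$.*

*Proof.* (a) Choose $Y$ so that each partial derivative of $g$ has constant sign on each component of its complement. Then $g\ge g(t)$ on an orthant of the ball.

(b) Where $f$ is $C^1$, let $b_i(x)=\inf\{|df(v)|:d\pi(v)=e_i\}$. Put $g_i(t)=\sup_{M_t}b_i$. For any $R>0$, choose a tame section $\sigma$ with $b_i\circ\sigma\ge\frac12\min(g_i,R)$. Then $|\partial_i(f\circ\sigma)|\ge\frac12\min(g_i,R)$ almost everywhere. The bound in (V) is independent of $R$, so we may let $R\to\infty$ and take $g=\sum g_i$. ∎

Suppose $k=1$, $M\subset{}^*\mathbb R\times\overline B(0,1)$, and $U:M\to[0,1]$ is tame. Apply (b) to $U$ together with the last $N-1$ coordinates. The component of $v_1$ along the slice has length at most $g$, and its orthogonal component has length at least $1$. So the derivative of $U$ normal to the slices satisfies
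$$|\partial_\nu U|\le g(t)\,(1+|\nabla'U|),\qquad\textstyle\int g\ \text{ limited}.\tag{2.1}$$

## 3. Poincaré cells

The constructions in this section can be made tamely in parameters. By saturation, their constants are uniform in tame families.

**Lemma 3.1.** *Let $\mu$ be a tame measure on a manifold $M$.*

*(a) If $M$ lies in the unit ball, it has a finite tame partition $(P_j)$ such that, for all admissible $u$,*
$$\sum_j\inf_c\int_{P_j}(u-c)^2d\mu\le C\int|\nabla u|^2d\mu .$$

*(b) Suppose $M\subset{}^*\mathbb R\times\overline B(0,1)$ and the first coordinate $t$ is a submersion. Up to a null set, $M$ has a finite tame partition into sets $P_j$ lying over intervals $I_j$, with the following property. There are tame $m_j>0$ and $g\ge0$, with $\mu_t(P_j)\le m_j(t)$ and $\int g$ limited, such that every admissible $u$ has locally absolutely continuous averages $z_j(t)$ satisfying*
$$\int_{P_j}(u-z_j(t))^2d\mu_t+\frac{m_j|z_j'|^2}{(1+g)^2}\le C\int|\nabla u|^2d\mu_t\qquad\text{a.e. on }I_j.$$

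*Proof.* Part (a) is trivial in dimension $0$. Assume it in dimension $d-1$.

To prove (b), partition the slices by (a) and refine the partition by (K). Subsets of cells inherit the inequality. Write $\Gamma_j=(t,\widetilde\Gamma_j)$. By (I), choose a tame $g$ lying between two and four times $\sum_j\int|\partial_t\widetilde\Gamma_j|\,ds$. By (V), $\int g$ is limited.

For generic $t$, the set $\{s:|\partial_t\widetilde\Gamma_j|\le g(t)\}$ has measure at least $1/2$. By (St) applied to its boundary, it contains a standard closed cube $Q$. By saturation, finitely many cubes suffice for all $t$. After subdividing the intervals, we may assume that $Q$ is constant on $I_j$.

Let $z_j(t)$ be the mean of $u\circ\Gamma_j(t,\cdot)$ over $Q$. Differentiating under the integral bounds the second term. The first is bounded by the slice inequality, together with
$$m_j(z_j-c)^2\le2|Q|^{-1}\int_{P_j}(u-c)^2d\mu_t\qquad\text{for every }c.$$

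To prove (a) in dimension $d$, split $M$ into pieces on which some coordinate is a submersion, and apply (b). The variable $\tau=\int(1+g)\,dt$ ranges over an interval of limited length $L$. After subdivision, $\varrho=m_j/(1+g)$ is monotone. Let $c$ be the value of $z_j$ at the end where $\varrho$ is largest. Cauchy–Schwarz gives
$$\int(z_j-c)^2\varrho\,d\tau\le L^2\int|dz_j/d\tau|^2\varrho\,d\tau .$$
Together with (b), this proves (a). ∎

Cover a ball $B$ of radius $r$ by much smaller balls with bounded overlap, and apply (a) to each. For every $\eta$, this gives a finite tame partition of $M\cap B$ for which the step function $Z[u]$ of cell means satisfies
$$\int_B(u-Z[u])^2d\mu\le\eta^2r^2\int_B|\nabla u|^2d\mu.\tag{3.1}$$

## 4. Tame almost-minimizers

**Theorem 4.** *Let $\mu,\kappa_1,\dots,\kappa_n$ be tame measures on a manifold $M$, let $\zeta_i\in{}^*\mathbb R$, and put*
$$E(u)=\int|\nabla u|^2d\mu+\sum_i\int(u-\zeta_i)^2d\kappa_i .$$
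*For every $\varepsilon$ and every positive $\omega\in{}^*\mathbb R$, there is a tame admissible $U$ with $E(U)\le(1+\varepsilon)\inf E+\omega$.*

The proof occupies Sections 4–6. We argue by induction on $d=\dim M$, the case $d=0$ being trivial.

**Lemma 4.1.** *For a tame family $E_t$ of such functionals in dimension $<d$, almost-minimizers can be chosen tamely in $t$. The same holds for*
$$E_t(f)+C\rho^{-2}\int(f-U_t)^2d\mu_t,$$
*provided each $M_t$ lies in a ball of radius $\rho$ and $U_t$ is a tame family with values in $[0,1]$.*

*Proof.* For the second functional we first check that tame almost-minimizers exist. Given $f$, apply the induction hypothesis to
$$E_t+\eta^{-1}\rho^{-2}\int(\,\cdot-Z[f])^2d\mu_t .$$
By (3.1), its value at $f$ is at most $(1+\eta)E_t(f)$. We obtain a tame $H$ with
$$E_t(H)\le(1+3\eta)E_t(f)+\omega,\qquad\rho^{-2}\int(H-f)^2d\mu_t\le C\eta\,(E_t(f)+\omega).$$
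Taking $\eta$ and $\omega$ small gives existence.

For either functional, (S) provides one tame family containing almost-minimizers for all $t$. By (I), their energies are approximated by a tame function, so definable choice applies. ∎

**Reduction to two values.** The energy $E(u,\zeta)$ is a nonnegative quadratic form in the pair $(u,\zeta)$. Hence
$$Q(\zeta)=\inf_uE(u,\zeta),\qquad R(u,\zeta)=E(u,\zeta)-Q(\zeta)\tag{4.1}$$
are also nonnegative quadratic forms.

Order the $\zeta_i$ and put $d_i=\zeta_{i+1}-\zeta_i$. Truncating $u$ to $[\zeta_i,\zeta_{i+1}]$ shows that $d_i^2Q(\mathbf 1_{>i})\le Q(\zeta)$. If $U_i$ is an almost-minimizer for the data $\mathbf 1_{>i}$, then $U=\zeta_1+\sum d_iU_i$ satisfies
$$R(U,\zeta)\le n\sum_i d_i^2R(U_i,\mathbf 1_{>i}).$$
It therefore suffices to treat
$$E(u)=\int|\nabla u|^2d\mu+\int u^2d\kappa_0+\int(1-u)^2d\kappa_1 ,$$
with all competitors taking values in $[0,1]$. After multiplying $E$ by a constant, our task is the following: *given $u$ of limited energy, find a tame $U$ with $E(U)\le E(u)+\varepsilon$.*

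**Gluing.** Write $dE(u)$ for the energy measure, and $E(u;A)$ for its mass on $A$. For $0\le\psi\le1$ and $\varepsilon\le1$, convexity gives
$$dE(\psi f+(1-\psi)f_1)\le(1+\varepsilon)\big[\psi\,dE(f)+(1-\psi)\,dE(f_1)\big]+\tfrac2\varepsilon|\nabla\psi|^2(f-f_1)^2d\mu.\tag{4.2}$$

A *plateau map* is a nondecreasing, piecewise affine, $(1+\varepsilon)$-Lipschitz map $\Psi$ of $[0,1]$ fixing $0$ and $1$. It satisfies $dE(\Psi f)\le(1+\varepsilon)^2dE(f)$. We can make it constant on each of finitely many given intervals of total length at most $\varepsilon/2$.

A *modification* of $u$ is an admissible function $u'(x)=F(x,u(x))$ with $F$ tame. It is tame on any tame set on which $u$ is tame. A tame set $A\subset\overline M$ is *tamable* if, for each $\varepsilon$, every $u$ of limited energy has a modification $u'$ that is tame on $A$ and satisfies $E(u')\le E(u)+\varepsilon$. Finite unions of tamable sets are tamable.

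Below, constants in $O(\varepsilon)$ depend only on $N$ and a bound for $E(u)$. Dilations preserve $E$ if $\mu$ is rescaled accordingly.

## 5. Balls away from a finite set

Fix an infinitesimal $\omega>0$. We first obtain tame approximations at the cost of a constant factor.

**Lemma 5.1.** *There are a nonempty finite set $X$ and standard $C,L$ with the following property. Let $B$ be a ball of radius $r$ with $LB\cap X=\emptyset$, and let $u$ be admissible. Put $e=E(u;LB)+\omega$. There is a continuous tame $U:\overline M\cap B\to[0,1]$ such that*
$$E(U;B)+r^{-2}\int_B(U-u)^2d\mu\le Ce,\qquad E(U;B\cap B')\le C\frac{r'}r\,e$$
*for every ball $B'$ of radius $r'$.*

*Proof.* **A construction on every ball.** Let $B^+$ be any ball, dilated to be the unit ball. Take its partition (3.1) with $\eta=1$. For each union $A$ of cells, put
$$F^A(f)=E(f;B^+)+\int_{B^+}(f-1_A)^2d\mu .$$

For each coordinate $t=x_l$, let $F_t^A$ be the corresponding slice functional, defined using $\nabla'$. Lemma 4.1 gives a tame $H$ with $\int F^A_t(H_t)\,dt\le2\inf F^A+\omega$. Put $U_A=\min(1,(3H-1)_+)$.

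Wherever $\nabla U_A\ne0$ we have $|H-1_A|\ge1/3$. So by (2.1), the $t$-density of the full energy $F^A(U_A)$ is at most $C(1+g^2)F^A_t(H_t)$.

Let $Y_l(B^+)$ be a finite set containing, for every $A$, the nongeneric values and the exceptional sets of Lemma 2.2(a) for $g$ and for a tame approximation of $F_t^A(H_t)$. These sets are tame in $B^+$, so their sizes are bounded by some standard $n$. If an interval $J$ lies at distance at least $\delta$ from $Y_l$, then
$$F^A(U_A;\{t\in J\})\le C_\delta|J|\,(\inf F^A+\omega).\tag{5.1}$$

List $0$, $1$ and the cell means of $u$ as $0=c_0<c_1<\dots<c_m=1$. Put $d_i=c_{i+1}-c_i$ and $A_i=\{Z[u]>c_i\}$. Truncation and (3.1) give $d_i^2\inf F^{A_i}\le2E(u;B^+)$. Since $\sum d_i=1$ and $\sum d_i1_{A_i}=Z[u]$, the function $U=\sum d_iU_{A_i}$ satisfies
$$E(U;\{t\in J\})+\int_{\{t\in J\}}(U-Z[u])^2d\mu\le C_\delta|J|\,(E(u;B^+)+\omega).\tag{5.2}$$

**The exceptional balls.** Set $1/\delta=8n\sqrt N+3$, and return to undilated coordinates. Call $(y,r)$ *good* if $B(y,r)$ lies in some $B^+$ of radius at most $r/\delta$ such that $\operatorname{dist}(y_l,Y_l(B^+))\ge2r$ for some $l$. For good pairs, the lemma follows from (5.2) and (3.1), provided $L\ge2/\delta$.

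Consider a continuous tame path of bad pairs that starts at $(y_0,r_0)$ and has $r\in[s,2s]$ throughout. Use $B^+=B(y_0,s/\delta)$. As long as $|y-y_0|\le s/\delta-2s$, each $y_l$ stays within $4s$ of $Y_l(B^+)$, and so moves by at most $8ns$. By the choice of $\delta$, the whole path therefore satisfies $|y-y_0|\le8n\sqrt N\,s$.

Decompose the tame set of bad pairs into cells, with $r$ as the first coordinate. The part of a cell over an $r$-interval is tamely path connected. Summing over dyadic ranges of $r$, we find for each cell a point $y_*$ such that $|y-y_*|\le Cr$ on that cell. Let $X$ contain these points, and take $L>C$. ∎

We now remove the constant factor.

**Proposition 5.2.** *Suppose $2B\cap X=\emptyset$ and $u$ has limited energy. There are a plateau map $\Psi$, a tame function $W$, and a tame cutoff $\chi$ supported in $B$ and equal to $1$ on $\frac12B$, such that*
$$E(\chi W+(1-\chi)\Psi u)\le E(u)+O(\varepsilon).$$
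*In particular, $\overline M\cap\frac12B$ is tamable.*

*Proof.* Dilate $B$ to the unit ball and fix a standard semialgebraic Lipschitz cutoff $\chi$. We work on $M\cap B$, and write $\|\cdot\|$ for its $L^2(\mu)$ norm. Call a function *spread* if its energy on every ball of infinitesimal radius is infinitesimal.

**Step 1: approximation at standard scales.** For small $\delta$, cover $\overline B$ by balls of radius $\delta$ whose $L$-dilates have bounded overlap. Let $U_a$ be the functions that Lemma 5.1 gives on these balls.

On the overlaps, the tame measures $(U_a-U_b)^2\mu$ have limited mass. Apply Lemma 2.2(a) and (I) to their coordinate marginals. This shows that they give infinitesimal mass to infinitesimal balls, except near finitely many standard points.

Choose a semialgebraic partition of unity $(\phi_a)$ with $|\nabla\phi_a|\le C/\delta$ that is constant near those points. To obtain one, compose an ordinary partition with a $2$-Lipschitz piecewise affine map, close to the identity, that collapses small cubes around the points. Then $U^\delta=\sum\phi_aU_a$ is tame and spread, and
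$$E(U^\delta;B)+\delta^{-2}\|U^\delta-u\|^2\le C$$
with $C$ independent of $\delta$.

Put $\|v\|_1^2=\|\nabla v\|^2+\int_Bv^2\,d(\mu+\kappa_0+\kappa_1)$. Admissible functions of limited norm, modulo those of infinitesimal norm, form a real Hilbert space, which is complete by saturation. In this space, a subsequence of $U^\delta-u$ converges weakly as $\delta\to0$ to some $v$ with $\|v\|\approx0$.

By Mazur's lemma, some finite convex combination $U$ of the $U^\delta$ satisfies $\|U-u-v\|_1<\varepsilon$. Let $\tilde u$ be $U-v$ truncated to $[0,1]$. Then $U$ is tame, spread and of limited energy, and
$$\|\tilde u-U\|\approx0,\qquad\|U-u\|\le2\varepsilon,\qquad\int\chi\,dE(\tilde u)\le\int\chi\,dE(u)+O(\varepsilon).\tag{5.3}$$
The last bound also holds with $1_B$ in place of $\chi$.

Choose $\Psi$ constant on standard neighbourhoods of the cell means of $u$ on $B$. By Chebyshev's inequality, for any $f$ defined on part of $M\cap B$,
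$$\mu\{\nabla\Psi f\ne0\}\ \text{ is limited whenever }\ \|f-u\|\ \text{ is limited}.\tag{5.4}$$

**Step 2: infinitesimal tubes.** Let $\nu$ be the standard measure obtained from $dE(U)$ by taking standard parts. It has no atoms, because $U$ is spread. By saturation, there is an infinitesimal $\rho>0$ such that:

- $\|\tilde u-U\|/\rho\approx0$;
- for every standard compact $K\subset B$, the energy of $U$ on the $\rho/4$-neighbourhood of $K$ is $\nu(K)+o(1)$.

We construct standard definable sets $B=\Sigma_N\supset\dots\supset\Sigma_0$ with $\dim\Sigma_k\le k$. Let $k\geq 1$. Up to a set of smaller dimension, $\Sigma_k$ is a finite disjoint union of pieces that, after rotation, are $C^1$ graphs $y=\phi(t)$ over open sets $T\subset\mathbb R^k$, with $|d\phi|\le\varepsilon$. For each graph, consider the tube
$$\mathcal T=\{(t,y)\in M\cap B:\ t\in{}^*T,\ |y-\phi(t)|<\rho\}.$$
On its slices put
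$$F_t(f)=E_t(f)+(\varepsilon\rho)^{-2}\int(f-U)^2d\mu_t .$$
Lemma 4.1 gives a tame $H$ with
$$F_t(H_t)\le(1+\varepsilon)F_t(\tilde u)+\rho\qquad\text{for a.e. }t.\tag{5.5}$$

Set $D=\Psi H-\Psi U$ and $A=\{\nabla\Psi U\ne0\}\cap\mathcal T$. Let $g$ be given by Lemma 2.2(b) for the map with components
$$(y-\phi(t))/\rho,\qquad\Psi U,\qquad D,\qquad D/\sqrt\rho\ \text{ truncated to }[-1,1].$$
By Lemma 2.2(a), (I) and (St), we can remove a closed definable set of dimension $<k$ from $T$ so that the remainder $T^\circ$ has the following property. On each standard compact subset of $T^\circ$, every $t$ is generic, and $g(t)$ and $\mu_t(A)$ are limited.

Define $\Sigma_{k-1}$ by removing from $\Sigma_k$ the graphs over the sets $T^\circ$. Since $\Sigma_0$ is finite, $\nu(\Sigma_0)=0$.

Choose compact parts of all these graphs whose union $K$ satisfies $\nu(B\setminus K)\le\varepsilon$. For each graph, choose a standard semialgebraic Lipschitz cutoff $\beta(t)$, compactly supported in $T^\circ$ and equal to $1$ near the projection of the chosen part.

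From now on we restrict each tube to $\operatorname{supp}\beta$. The restricted tubes are disjoint, since they are infinitely close to disjoint standard compact sets. Put $b(t)=\beta(t)\chi(t,\phi(t))$.

**Step 3: the energy in a tube.** We claim that
$$\int_{\mathcal T}b\,dE(\Psi H)\le(1+O(\varepsilon))\int_{\mathcal T}b\,dE(\tilde u)+o(1).\tag{5.6}$$

The shear $y\mapsto y-\phi(t)$ changes energies by a factor $1+O(\varepsilon)$, so we may assume $\phi=0$. The vectors of Lemma 2.2(b) are then $v_i=e_i+O(\rho)$. Let $\nabla_tf$ denote the first $k$ components of $\nabla f$. We obtain
$$|\nabla f|^2=(1+o(1))\big(|\nabla'f|^2+|\nabla_tf|^2\big),\qquad df(v_i)=(\nabla_tf)_i+O(\rho|\nabla f|).$$
By (5.5), only the $\nabla_t$ part of (5.6) remains to be checked.

*First, $\|\nabla_tD\|\approx0$.* The choice of $g$ gives
$$|\nabla_tD|\le C\big(\sqrt\rho+1_{\{|D|\ge\sqrt\rho\}}+\rho|\nabla'D|\big).$$
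By (5.5), $\|\nabla'D\|$ is limited and $\mu\{|D|\ge\sqrt\rho\}\le C\rho$. By (5.4), $\mu\{\nabla D\ne0\}$ is limited. This proves the assertion. It also shows that $\Psi H$ has limited energy on the tube.

*Second, for $v=\Psi\tilde u-\Psi U$,*
$$\int_{\mathcal T}b\,\nabla_t\Psi U\cdot\nabla_tv\,d\mu\approx0.\tag{5.7}$$
Here $\|v\|\approx0$ and $\|\nabla v\|$ is limited. We have $|\nabla_t\Psi U|\le C+C\rho|\nabla\Psi U|$. So, with infinitesimal $L^2$ error, the $i$-th component of $\nabla_t\Psi U$ can be replaced by a limited tame function $f$ that vanishes outside $A$.

Parametrize $1_A\mu$ by (K), and consider one chart $\Gamma$. Its density $q$ is limited, because $\mu_t(A)$ is. Extend $q$, $f\circ\Gamma$ and $y\circ\Gamma/\rho$ by zero. By (V), Lemma 2.2(a) and (St), their gradients are limited on standard compact subsets of a standard open set $O$ of full measure. On $O$, the functions $q$ and $bf\circ\Gamma$ therefore have continuous standard parts.

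Hence for each $\eta$ there is a standard $\varphi\in C_c^\infty(O\cap\{\operatorname{st}q>0\})$ with
$$\int|bf\circ\Gamma-\varphi/q|^2\,q\,dt\,ds\le\eta^2 .$$
Up to an error $C\eta$, the contribution of this chart and component to (5.7) is
$$\int\varphi\,(\nabla_tv)_i\circ\Gamma\ \approx\ \int\varphi\,\partial_{t_i}(v\circ\Gamma)\ =\ -\int(\partial_{t_i}\varphi)\,v\circ\Gamma\ \approx\ 0 .$$
Here we used that $q$ has a standard positive lower bound on $\operatorname{supp}\varphi$. Since $\eta$ is arbitrary, (5.7) follows.

Expanding the square and using both facts, we get
$$\int b\,|\nabla_t\Psi\tilde u|^2d\mu\ \ge\ \int b\,|\nabla_t\Psi U|^2d\mu+o(1)\ =\ \int b\,|\nabla_t\Psi H|^2d\mu+o(1).$$
This proves (5.6).

**Step 4: gluing.** On each tube, let $\psi$ be $\beta(t)$ times a piecewise affine cutoff in $|y-\phi(t)|$ that equals $1$ up to $\rho/2$ and vanishes beyond $3\rho/4$. Then $|\nabla\psi|\le10/\rho$. Put $W=\Psi U+\sum\psi D$, and apply (4.2) with the weight $\chi$. There are three terms.

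- The $\Psi U$ term is $O(\varepsilon)$, by the choice of $\rho$ and $K$.
- The $\Psi H$ terms are bounded by (5.6), since $\chi\psi\le b+o(1)$ and $b\le\chi+o(1)$.
- The cutoff term is $O(\varepsilon)$, since (5.5) gives $\sum\|D\|^2=O(\varepsilon^2\rho^2)$.

With (5.3), this yields $\int\chi\,dE(W)\le\int\chi\,dE(u)+O(\varepsilon)$ and $\|W-\Psi u\|=O(\varepsilon)$. A final application of (4.2), with the cutoff $\chi$, completes the proof. ∎

## 6. Annuli

It remains to treat the unlimited ranges of scales around the points of $X$.

**Proposition 6.1.** *If $0<a<b$ and $X$ misses $\{a/2<|x-x_0|<2b\}$, then $\overline M\cap\{a\le|x-x_0|\le b\}$ is tamable.*

*Proof.* Use the conformal coordinates $t=\log|x-x_0|$ and $\sigma\in S^{N-1}$, absorbing the conformal factor into $\mu$. Call a $t$-interval tamable if the part of $\overline M$ over it is tamable.

By Proposition 5.2, intervals of limited length are tamable. We may therefore discard such intervals, and in particular unit neighbourhoods of any finitely many cut points.

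Apply Lemma 3.1(b). The set $\{g>1\}$ has limited length. So we may work on a compact interval over all of which the sets $P_j$ are defined, the $m_j$ are $C^1$, and
$$\int_{P_j}(u-z_j)^2d\mu_t+m_j|z_j'|^2\le C\int|\nabla u|^2d\mu_t.\tag{6.1}$$

We prove the following statement by downward induction on the set of indices $\mathcal K$. The case $\mathcal K=\emptyset$ is the proposition.

*If $m_j\ge1$ on $J$ and $\int_Jdt/m_j$ is limited for every $j\in\mathcal K$, then $J$ is tamable.*

**Stage 1: reduction to small resistance.** Skip this stage if $\mathcal K=\emptyset$. Otherwise put $\rho=\sum_{j\in\mathcal K}1/m_j\le|\mathcal K|$. Cut $J$ into intervals on which either $|\rho'|\ge\varepsilon\rho$ or $|\rho'|\le\varepsilon\rho$. Let $\delta$ be arbitrary.

On an interval of the first kind, $\rho$ decays exponentially from one end. After discarding a part of limited length, we have $\int\rho\le\delta$.

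On an interval of the second kind, use Lemma 2.1 to choose a tame $s(t)$ with $|s'/\rho-1|\le\varepsilon$. Cut again so that $s$ is $C^1$. The embedding
$$(t,\sigma)\mapsto(s(t),\rho(t)\sigma)\in{}^*\mathbb R^{N+1}$$
has an image of limited diameter, and it multiplies the metric by $(1+O(\varepsilon))\rho^2$. With the measure $\rho^2\mu$, it preserves energies up to a factor $1+O(\varepsilon)$.

Apply Section 5 to this new $d$-dimensional manifold, which has its own finite exceptional set. Remove $s$-intervals of length $\delta/2$ around that set and around the two ends. The rest is covered by finitely many balls to which Proposition 5.2 applies, with errors as small as we wish. The plateau maps used there are also applied to $u$ on the rest of $M$.

The distortion errors are proportional to the energies of disjoint regions. So at total cost $O(\varepsilon)$, we make $u$ tame over $J$, apart from the discarded intervals and at most $n$ disjoint intervals $J'$ with $\int_{J'}\rho\le\delta$. The number $n$ does not depend on $\delta$.

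**Stage 2: the remaining intervals.** If $\mathcal K=\emptyset$, take $J'=J$. For $j\in\mathcal K$, (6.1) shows that $z_j$ oscillates by at most $C\sqrt\delta$ on each $J'$. For small $\delta$, one plateau map $\Psi_1$ sends each of these ranges to a single value $\zeta_j=\zeta_j(J')$.

Put $u_1=\Psi_1u$. By (6.1), the sum of the integrals $\int_{P_j}(u_1-\zeta_j)^2d\mu$ over $j\in\mathcal K$ and all $J'$ is at most some standard $C_1$. Over each $J'$, choose tame slice almost-minimizers $H_t$, with infinitesimal total additive error, for
$$E_t(f)+\frac\varepsilon{C_1}\sum_{j\in\mathcal K}\int_{P_j}(f-\zeta_j)^2d\mu_t .$$

Let $\Psi_2$ be a plateau map that is constant on standard neighbourhoods of the $\zeta_j$. Put $W=\Psi_2H$ and $u_2=\Psi_2u_1$. Then the following quantities are limited, the last two for $j\in\mathcal K$:
$$\int|\nabla'W|^2d\mu,\qquad\mu(P_j\cap\{\nabla W\ne0\}),\qquad\int_{P_j}(W-u_2)^2d\mu.\tag{6.2}$$

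Let $m=\max(1,\max_{j\notin\mathcal K}m_j)$, and take $g$ from (2.1) for $W$. For small $\gamma$, let $Y$ consist of $\{gm>\gamma\}$, the nongeneric values and the endpoints of $J'$. The number of components of $Y$ is bounded independently of $\gamma$, and $\int_Ydt/m\le\gamma^{-1}\int g$.

Using an approximate primitive of $1/m$, choose a tame cutoff $\chi(t)$ that vanishes near $\overline Y$ and satisfies
$$|\chi'|\le\gamma/m,\qquad\int|\chi'|\le C,\qquad\int_{J'\cap\{\chi<1\}}\frac{dt}m\ \text{ limited}.$$

Use (6.2) for $j\in\mathcal K$, and $\mu_t(P_j)\le m$ for $j\notin\mathcal K$. This gives
$$\int\chi|\partial_\nu W|^2d\mu\le C\gamma^2+C\gamma\int g,\qquad\int|\chi'|^2(W-u_2)^2d\mu\le C\gamma^2+C\gamma\int|\chi'| ,$$
with $C$ independent of $\gamma$. Take $\gamma$ small. By (4.2) and almost-minimality on slices, replacing $u_2$ by $\chi W+(1-\chi)u_2$ over all the $J'$ gives a function of energy at most $E(u)+O(\varepsilon)$. It is tame where $\chi=1$.

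Finally, split $J'\cap\{\chi<1\}$ into intervals on which either $m=1$ or $m=m_j$ for one $j\notin\mathcal K$. Those of the first kind have limited length. Those of the second kind are tamable by the statement for $\mathcal K\cup\{j\}$. ∎

**End of the proof of Theorem 4.** Since $u$ is continuous, a plateau map makes it constant on $\overline M\cap B(x_0,a)$ for all $x_0\in X$ and some $a>0$.

Let $x$ be any other point of $\overline M$, and let $x_0$ be a nearest point of $X$. The points $x$ for which $|x-x_0|$ is within a factor $2$ of some $|x_1-x_0|$, with $x_1\in X\setminus\{x_0\}$, are covered by finitely many balls from Proposition 5.2. The remaining points lie in finitely many annuli from Proposition 6.1. Finitely many modifications therefore make $u$ tame everywhere, at arbitrarily small standard cost. ∎

## 7. Eigenvalues

Write $\mathcal D(u)=\int|\nabla u|^2d\mu$.

### Proof of Theorem 3

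Fix $p\in{}^*P$, and dilate so that $\Lambda_k=1$. We construct a $k$-dimensional space of tame functions with Rayleigh quotient at most $1+O(\varepsilon)$.

**Localization.** Choose a standard $r$ for which there is a partition $\sum\chi_a^2=1$, subordinate to balls of radius $r$, with $\sum|\nabla\chi_a|^2\le\varepsilon$. Call a ball of radius $r$ *low* if it supports a function with quotient at most $1+4\varepsilon$.

If there are $k$ disjoint low balls, let $\mathcal L$ be the span of the corresponding functions.

Otherwise all low balls lie in a union $A$ of fewer than $k$ balls of radius $3r$. By the IMS localization formula, the form $\mathcal D-(1+3\varepsilon)\|\cdot\|^2$ is nonnegative on functions vanishing on $A$. Choose $\chi^2+\tilde\chi^2=1$ such that $\tilde\chi=0$ on $A$, $\chi$ is supported within a limited distance of $A$, and $|\nabla\chi|^2+|\nabla\tilde\chi|^2\le\varepsilon$. Take a $k$-dimensional space $\mathcal L_0$ with quotient at most $1+\varepsilon$. By IMS again, the form is negative at $\chi u$ for every nonzero $u\in\mathcal L_0$. Put $\mathcal L=\chi\mathcal L_0$.

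In both cases, $\mathcal L$ has dimension $k$ and quotient at most $1+4\varepsilon$, and it is supported in finitely many balls of limited radius.

**Taming.** By (3.1), there is a finite tame partition of $M$ with $\|u-Z[u]\|^2\le\eta^2\mathcal D(u)$ on $\mathcal L$. Apply Theorem 4 to
$$E(f,Z)=\mathcal D(f)+\eta^{-1}\|f-Z\|^2 .$$
For an orthonormal basis $(u_i)$ of $\mathcal L$, choose tame $U_i$ with $R(U_i,Z[u_i])\le\eta/k$, in the notation of (4.1). Let $u=\sum a_iu_i$ have norm $1$, and put $U=\sum a_iU_i$. Then
$$E(U,Z[u])\le Q(Z[u])+\eta\le(1+\eta)\mathcal D(u)+\eta .$$
Hence $\mathcal D(U)\le1+4\varepsilon+O(\eta)$ and $\|U-u\|=O(\sqrt\eta)$. For small $\eta$, the $U_i$ span the required space.

**Definability.** By (S) and transfer, one definable family of $k$-tuples of continuous functions contains such a basis for every real $p$. By (I) and transfer, the Rayleigh quotient of $\sum a_iU_i$ agrees up to a factor $1\pm\varepsilon$ with a definable function of $p$, the tuple and $a$. Take the supremum over $a$ and then the infimum over tuples. The result is definable and equals $(1+O(\varepsilon))\Lambda_k(p)$. ∎

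### Proof of Theorem 1

We return to standard notation.

**Polynomial bounds.** On a compact connected $d$-manifold, possibly with smooth boundary and Neumann conditions,
$$c\,h^{2d}\le\lambda_k\,e^{2S_k/h}\le C\,h^{-d}.\tag{7.1}$$
We recall the argument, which goes back to [HKS, Mi].

For the upper bound, take disjoint sets $\mathcal C(x_i,S)$ with $S=S_k-h$, and use on each the function $\min(1,(V(x_i)+S-V)/h)$. If $S_k=0$, use disjoint bumps at scale $h$ instead.

For the lower bound, put $S=S_k+h$. Go through an $h$-net in order of increasing $V$. Keep a point $x$ if $\mathcal C(x,S)$ misses the corresponding sets of all points already kept. At most $k-1$ points are kept, and for every net point $x$ the set $\mathcal C(x,S)$ contains a kept point. So $x$ is joined to a kept point by a chain of $O(h^{-d})$ overlapping balls of radius $3h$ on which $V\le V(x)+S_k+O(h)$. If $u$ has mean zero on the kept balls, the Poincaré inequality along these chains gives $\|u\|^2\le Ch^{2-2d}e^{2S_k/h}\mathcal D(u)$. This proves (7.1).

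**Setting (a).** Embed the manifold isometrically and analytically [N]. The weights $e^{-2V/h}$ form a definable family. By Theorem 3, there are definable $F_\varepsilon$ with $|\lambda_k/F_\varepsilon-1|\le\varepsilon$.

Each ratio $F_\varepsilon/F_{1/2}$ has a limit as $h\to0$. Hence $\lambda_k/F_{1/2}$ has a positive finite limit, and $\lambda_k\sim F$ for a definable $F$.

Put $G=Fe^{2S_k/h}$. The definable function $hG'/G$ has a limit $\alpha_k$, which is finite by (7.1). Take $\ell_k=h^{-\alpha_k}G$.

In a definable family, $S_k=-\lim\frac h2\log F_{1/2}$ and $\alpha_k=\lim\log(F_{1/2}e^{2S_k/h})/\log h$ are definable in the parameter.

**Setting (b).** The confinement assumptions imply $V\to\infty$ [De, Lemma 1.1]. For large $b$, the domain $\Omega=\{V<b\}$ is smooth and connected, and has the same heights $S_k$.

On both $\mathbb R^d$ and $\Omega$, the conjugated quadratic form is
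$$\int h^2|\nabla v|^2+(|\nabla V|^2-h\Delta V)v^2,$$
with an additional nonnegative term $h\int_{\partial\Omega}|\nabla V|v^2$ on $\Omega$. The potential in this form has a positive lower bound outside a fixed compact set. Bumps at scale $\sqrt h$ near a minimum show that the first $k$ eigenvalues are $O(h)$.

The standard Agmon estimate and a cutoff then give $|\lambda_k-\lambda_k^\Omega|=O(e^{-a/h})$, where $a\to\infty$ as $b\to\infty$. By (7.1), $\lambda_k\sim\lambda_k^\Omega$ for large $b$. If $V$ is analytic, the argument of setting (a) applies to $\Omega$.

In the remaining case, it suffices to find diffeomorphisms $\Phi$, arbitrarily $C^1$-close to the identity, such that $V\circ\Phi$ is definable near $\overline\Omega$. Such a change of variables multiplies $\lambda_k^\Omega$ by a factor close to $1$, uniformly in $h$, so we again obtain the functions $F_\varepsilon$.

Near each critical point, compose the given chart with the inverse of its affine approximation, and cut off to the identity in a small ball. This replaces $V$ by a function $V_1$ that is analytic near its critical points. Put $V_2=\chi V_1+(1-\chi)P$. Here $\chi$ is a $C^1$ semialgebraic cutoff equal to $1$ near those points and supported where $V_1$ is analytic, and $P$ is a polynomial $C^1$-close to $V_1$ on a large ball.

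Then $V_2$ is definable on that ball. Moreover $V_2=V_1\circ\Phi_2$, where $\Phi_2(x)$ follows the flow of $\nabla V_1/|\nabla V_1|^2$ from $x$ for time $V_2(x)-V_1(x)$. This map is $C^1$-close to the identity. ∎

## 8. Proof of Theorem 2

Put $\vartheta=h/2$ and $w=e^{-V/\vartheta}$.

Both potentials are lower-order perturbations of positive quasi-homogeneous polynomials. They satisfy $|\nabla V|\gtrsim V^{3/4}$ and $|\Delta V|\lesssim V$ at infinity, so they belong to setting (b).

Direct differentiation shows that the critical set consists of the origin and two wells of depth $S$:

- in (i), the points $x=x_*=\sqrt{3c/4}$, $y=\pm x_*^{3/2}$;
- in (ii), the Morse–Bott spheres $x=\pm x_*$, $|y|=x_*=\sqrt{4/5}$, $s=t=0$.

Thus $S_3=0$, and $\lambda_3\ge h^C$.

The reflection $y\mapsto-y$ in (i), or $x\mapsto-x$ in (ii), exchanges the wells. We integrate over one half-space. The test functions below show that the lowest odd eigenvalue is exponentially small, so it is $\lambda_2$. The Neumann gap of the half-space is therefore at least $\lambda_3$. Hence the odd eigenfunction $u$, normalized to have mean $1$ on the half-space, satisfies
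$$\int(u-1)^2w=o\Big(\int w\Big),\qquad\lambda_2\sim h^2\,\mathcal D(u)\Big/\!\int w.\tag{8.1}$$

### Part (i)

For $x^6\gg\vartheta$, the mass of the valley and the conductance across the ridge $y=0$ are given asymptotically by
$$m(x)=\sqrt{\frac{\pi\vartheta}{4x^3}}\;e^{(cx^6-x^8)/\vartheta},\qquad n(x)=\sqrt{\frac{8x^3}{\pi\vartheta}}\;e^{-((1-c)x^6+x^8)/\vartheta}.$$
Put $\tau=x^6/\vartheta-\log(\sqrt2/A^2)$ and $\kappa=2^{c/2}A^{1-2c}$. On each window $|\tau|\le T$ we have $x^6/\vartheta\sim|\log h|/6$, and so
$$(m\,z_x^2+n\,z^2)\,dx=(1+o(1))\,\kappa\,\big(e^{c\tau}z_\tau^2+e^{(c-1)\tau}z^2\big)\,d\tau .$$
Beyond the window,
$$\int_{\tau>T}n\,dx=O(\kappa e^{(c-1)T}),\qquad\int_{\tau>T,\ x\le x_*}\frac{dx}m=O(\kappa^{-1}e^{-cT}).\tag{8.2}$$

Let $J$ be the infimum of $\int_{\mathbb R}(e^{c\tau}z_\tau^2+e^{(c-1)\tau}z^2)\,d\tau$ subject to $z(+\infty)=1$. The minimizer is a multiple of $\xi^cK_c(\xi)$, where $\xi=2e^{-\tau/2}$ and $K_c$ is the modified Bessel function. It has the expansion
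$$z=1+\frac{\Gamma(-c)}{\Gamma(c)}e^{-c\tau}+O(e^{-\tau}).$$
Therefore $J=\lim_{\tau\to\infty}e^{c\tau}z_\tau=\Gamma(1-c)/\Gamma(c)$.

We show that $\mathcal D(u)\sim\kappa J$. Below, $o_T(1)$ tends to $0$ when first $h\to0$ and then $T\to\infty$.

*Upper bound.* Use the test function $z(\tau)\,\Phi(y\sqrt{2x^3/\vartheta})$ for $x>0$, extended by zero. Here $\Phi(r)=\int_0^{\min(r,T)}e^{-s^2}ds\big/\int_0^Te^{-s^2}ds$. The profile $z$ is almost optimal, with $z=0$ for $\tau\le-T$ and $z=1$ for $\tau\ge T$.

The $x$-derivative of the second factor is $O(y/x)=o(1)$ times its $y$-derivative. With (8.2), the energy is at most $\kappa(J+o_T(1))$.

*Lower bound.* Let $z(x)$ be the average of $u\big(x,\sqrt{x^3+\sigma\sqrt\vartheta}\,\big)$ over $|\sigma|\le T$, with weight $e^{-\sigma^2}$. These curves have bounded slope up to $x_*$, and slope $o(1)$ in the window. In the window, Cauchy–Schwarz and $u(x,0)=0$ give
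$$m\,z_x^2\le(1+o_T(1))\int(u_x^2+o(1)u_y^2)\,w\,dy,\qquad n\,z^2\le(1+o(1))\int u_y^2\,w\,dy .$$

Beyond the window, $m z_x^2\le C\int|\nabla u|^2w\,dy$. By (8.1), $z=1+o(1)$ at some point of $[x_*-\sqrt\vartheta,x_*]$. Then (8.2) and $\mathcal D(u)=O(\kappa)$ give $z=1+o_T(1)$ at $\tau=T$. Hence $\mathcal D(u)\ge\kappa(J-o_T(1))$.

Finally, $\int w\sim\pi h\,e^{2S/h}/\sqrt{\det\operatorname{Hess}V(\mathbf m_+)}$, so (8.1) gives the stated formula.

### Part (ii)

Here $\int w\asymp\vartheta^2e^{S/\vartheta}$. By (8.1) and Theorem 1, it suffices to prove
$$\mathcal D(u)\asymp\vartheta/\log|\log\vartheta| .$$

*Upper bound.* For $\vartheta^{1/4}\le x\le\vartheta^{1/8}$, integrating in $y$ and $t$ gives
$$\int w\,dy\,ds\,dt\ \lesssim\ \sqrt\vartheta\,x\int\sqrt{\frac{\vartheta}{s^2+x^4}}\;e^{-x^4s^2/\vartheta}\,ds\ \lesssim\ \vartheta x\Big(1+\log\frac{\vartheta^{1/8}}x\Big).$$
The optimal function of $x$ alone that rises from $0$ to $1$ on this interval therefore has energy $\lesssim\vartheta/\log|\log\vartheta|$.

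*Lower bound.* Put
$$b=\min(1,\vartheta^{1/4}/x^2),\qquad l=1+\min\big(\log_+(x/\vartheta^{1/4}),\ \log_+(\vartheta^{1/8}/x)\big).$$
For $0\le x\le x_*$, let $z(x)$ be the average of $u$ over the points
$$y=e\sqrt{x^2+\sigma\sqrt\vartheta},\qquad s=b\,\vartheta^{1/4}\exp(\theta l),\qquad t=b\,\vartheta^{1/4}\theta'\exp(-\theta l),$$
where $e\in S^2$, $\sigma\in[1,2]$ and $\theta,\theta'\in[0,1]$.

As $x$ varies, these curves have bounded slope, and on them $V\le C\vartheta-x^8/5$. The Jacobian of the parametrization is $\asymp\vartheta(x+\vartheta^{1/4})\,l\,b^2$. We have $z(0)=0$, and by (8.1), $z=1+o(1)$ at some point near $x_*$. Cauchy–Schwarz now gives
$$\frac1{\mathcal D(u)}\ \lesssim\ \int_0^{x_*}\frac{e^{-x^8/(5\vartheta)}\,dx}{\vartheta\,(x+\vartheta^{1/4})\,l\,b^2}\ \lesssim\ \frac{\log|\log\vartheta|}\vartheta .\qquad∎$$
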